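\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\ot}{\otimes}
\newcommand{\RC}{\mathrm{RC}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\erfc}{\operatorname{erfc}}

\begin{document}

\begin{center}
{\Large\bf Diffusive Broadening of Fronts}\vspace{1mm}\\
{\Large\bf in Box-Ball Systems of Arbitrary Rank}\vspace{3mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
{\small
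{\sc Abstract:}
Generalized hydrodynamics predicts that a box-ball system started from a random
domain wall develops fronts shaped like error functions, with explicit diffusion
constants. We prove this prediction, for densities averaged on the scale
$\sqrt t$, at every front carried by a single mode and at every front of the
one-color system. It follows from a limit theorem for the space-time
fluctuations of all the conserved charges, valid in type $A^{(1)}_n$ with
arbitrary Kirillov-Reshetikhin crystals as boxes and carriers. The proof uses
rigged configurations as action-angle variables.}
\end{quotation}

\section{Introduction}\label{sec:intro}

The box-ball system \cite{TS} is a soliton cellular automaton that arises from
a solvable vertex model at $q=0$ \cite{FOY,HHIKTT}. Kuniba, Okado, Sakamoto,
Takagi and Yamada \cite{KOSTY} identified the Kerov-Kirillov-Reshetikhin (KKR)
bijection, with its nested family of $n$ Young diagrams, as the inverse
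scattering transform of the $A^{(1)}_n$ automaton. The diagrams are conserved
and the riggings grow linearly in time. We use this linearization to solve a
problem about a random gas of solitons.

Fill the two halves of the lattice with independent random boxes, using a
different law on each half. According to generalized hydrodynamics, the density
develops plateaux separated by fronts, one for each type $\alpha$ of Bethe
string. Kuniba, Misguich and Pasquier worked this out for $n=1$ \cite{KMP1} and
for the complete box-ball system of higher rank \cite{KMP2}. They predicted, and
observed in simulations, that the mean density near the front of speed
$\zeta_\alpha$ is
\begin{equation}\label{eq:erf}
\varrho^>+\frac{\varrho^<-\varrho^>}{2}\,
\erfc\Bigl(\frac{x-\zeta_\alpha t}{\sqrt{2D_\alpha t}}\Bigr),
\end{equation}
where $\varrho^<$ and $\varrho^>$ are the densities on its two sides and
\begin{equation}\label{eq:D}
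D_\alpha=\frac1{\sigma_\alpha^2}\sum_\beta (A^{\dr}_{\alpha\beta})^2\,
\sigma_\beta\,y_\beta(1+y_\beta)\,|v_\alpha-v_\beta| .
\end{equation}
Here $\sigma$ is the hole density, $y$ is the ratio of string density to hole
density, $v$ is the effective speed and $A^{\dr}$ is the dressed phase shift.
Formula (\ref{eq:D}) is an instance of the general prediction for diffusion in
integrable systems \cite{DBD,GHKV}. To our knowledge (\ref{eq:erf}) and
(\ref{eq:D}) have not been proved, even for $n=1$.

For $n=1$, the effective speeds were established in \cite{FNRW}, and Croydon and
Sasada \cite{CS} proved the Euler scale hydrodynamic limit for solitons of
bounded size. The known results on dynamical fluctuations concern stationary
states with $n=1$. A central limit theorem for the ball current is in
\cite{CKST}. In the work closest to ours, Olla, Sasada and Suda \cite{OSS} show
that a tagged soliton converges to a Brownian motion. For $n\ge2$, the Young
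diagrams of a random path were studied in \cite{KLO,KL}. For fluctuations in
other integrable systems, see \cite{PW,FO} on hard rods and \cite{AN} on the
Toda lattice.

Our main Theorem \ref{th:main} determines the order $\sqrt t$ correction to the
Euler scale profile, out of equilibrium, jointly for all charges and at all
space-time points. The rank, the boxes and the carrier are arbitrary, and there
is no cutoff on the size of solitons. It has three consequences.
\begin{itemize}
\item Away from the fronts the fluctuations are Gaussian. Their variance is the
one predicted in \cite{DSp,KMP3} (Corollary \ref{cor:gauss}).
\item In a typical sample, a front carried by one mode is sharp on the scale
$\sqrt t$. Its position is Gaussian with variance $D_\alpha t$, and averaging
over the position gives (\ref{eq:erf}) (Corollary \ref{cor:front}).
\item In a homogeneous state, each normal mode is translated rigidly by a
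Brownian motion with diffusion constant (\ref{eq:D}) (Theorem \ref{th:mode}).
\end{itemize}

The method is as follows. By \cite{KOSTY}, time evolution merely translates the
counting function of the riggings of each type. We show that the number of
strings to the left of any site can be read from this function, with an error
that does not grow with time or with the size of the system. Thus the state at
time $t$ solves the integrated hydrodynamic equation of \cite{DSY,CS} with
random input, up to logarithmic errors. In the limit this input consists of
independent Brownian motions, one for each type of string. This makes rigorous
the picture in \cite{GHKV} of diffusion as an accumulation of fluctuating phase
shifts.

Section \ref{sec:model} sets up the model and states the results. Section
\ref{sec:det} contains the deterministic estimates, and Section \ref{sec:random}
treats random paths. The limit theorems are proved in Section \ref{sec:proof}.
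Appendix \ref{app} lists the known facts (A1)--(A6) on which we rely.

\section{$A^{(1)}_n$ automaton with a domain wall}\label{sec:model}

Throughout, $\alpha=(a,k)$ and $\beta=(b,j)$ run over
$\{1,\ldots,n\}\times\Z_{\ge1}$. Vectors indexed in this way are multiplied
componentwise, and $\langle c,N\rangle=\sum_\alpha c_\alpha N_\alpha$. Let
$(C_{ab})$ be the Cartan matrix of $A_n$ and set
\[
A_{\alpha\beta}=C_{ab}\min(k,j).
\]
The letter $\gamma$ denotes small positive constants. These, and the constants
in $O(\cdot)$, do not depend on $\alpha$.

\subsection{Crystals}
Let $B^{a,k}$ be the Kirillov-Reshetikhin crystal of $a\times k$ semistandard
tableaux with letters $1,\ldots,n+1$, and let $u^{a,k}$ be its highest element.
A {\em path} is an element of a tensor product of such crystals. It is
{\em highest} if it is killed by $\tilde e_1,\ldots,\tilde e_n$. We use the
tensor product convention of \cite{KOSTY}, in which
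\begin{equation}\label{eq:eps}
\varepsilon_i(p\ot p')=\max\bigl(\varepsilon_i(p),\,
\varepsilon_i(p')-\wt_i(p)\bigr),\qquad \wt_i=\varphi_i-\varepsilon_i .
\end{equation}
Prefixes and concatenations of highest paths are highest.

We write $\simeq$ for the combinatorial $R$. The local energy $H$ on
$B^{a,k}\ot B^{b,j}$ is invariant under $\tilde e_1,\ldots,\tilde e_n$. It is
normalized so that $H(u^{a,k}\ot u^{b,j})=0$ and
$0\le H\le\min(a,b)\min(k,j)$. When $\chi\in B^{a,k}$ is carried through a path,
$\chi\ot p\simeq p'\ot\chi'$, we let $E(\chi;p)$ be the sum of the local energies
met on the way. It is constant on the classical component of $\chi\ot p$. Put
$E_\alpha(p)=E(u^{a,k};p)$.

Fix a nonempty tensor product $B$ of Kirillov-Reshetikhin crystals. Its elements
are the states of one box. Let $L_\alpha$ be the number of factors of $B$ equal
to $B^{a,k}$. Fix also a carrier $B^{r,l}$, and put
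\[
\Lambda_\alpha=\sum_j\min(k,j)L_{(a,j)},\qquad
\kappa_\alpha=\delta_{ar}\min(k,l).
\]
The time evolution on a tensor power of $B$ is defined by
$u^{r,l}\ot p(t)\simeq p(t+1)\ot\chi$. We allow $l=\infty$, which means that the
carrier is wider than the total number of letters in the system. The $n$-color
box-ball system has $B=B^{1,1}$. The complete system of \cite{KMP2} has
$B=B^{1,1}\ot\cdots\ot B^{n,1}$.

\subsection{Rigged configurations}
The KKR bijection, as extended in \cite{KSS,DS}, assigns to each path $p$ a
multiset $\RC(p)$ of {\em strings}. A string has a type $\alpha=(a,k)$, consisting
of a color and a length, and an integer {\em rigging}. Let $N_\alpha(p)$ be the
number of strings of type $\alpha$. For $p\in B^{\ot m}$ the {\em vacancy numbers}
are
\[
P(p)=m\Lambda-AN(p).
\]
For other paths, $m\Lambda$ is replaced by the analogous sum over the tensor
factors. A string is {\em singular} if its rigging equals its vacancy number. By
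(A4), with $E_{(a,0)}=0$,
\begin{equation}\label{eq:NE}
N_{(a,k)}=2E_{(a,k)}-E_{(a,k-1)}-E_{(a,k+1)},\qquad
(AN)_{(a,k)}=\sum_bC_{ab}E_{(b,k)}.
\end{equation}

\subsection{Domain wall and charges}
Given fugacities $z_1>\cdots>z_{n+1}>0$, let $\pi$ be the probability on $B$, or on
$B^{a,k}$, proportional to $\prod_iz_i^{\#\{\text{letters }i\}}$. If $B$ has a
factor of every height $1,\ldots,n$, we also allow the {\em empty} law, which is
concentrated on the tensor product of the highest tableaux. Let $e_\alpha$ be the
mean of $E(\chi;p)$ for independent $\chi\in B^{a,k}$ and $p\in B$ with law $\pi$.
Set $e_{(a,0)}=0$ and
\begin{equation}\label{eq:dens}
\rho_\alpha=2e_{(a,k)}-e_{(a,k-1)}-e_{(a,k+1)},\qquad
\sigma_\alpha=\Lambda_\alpha-\sum_bC_{ab}e_{(b,k)},\qquad
y_\alpha=\frac{\rho_\alpha}{\sigma_\alpha}.
\end{equation}
These are the string density, the hole density and their ratio. For expressions
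in terms of Schur functions, see \cite{KLO,KMP2}. Lemma \ref{le:mean} will show
that $\sigma_\alpha\ge\gamma$ and $y_\alpha=O(e^{-\gamma k})$, and that
$y_\alpha>0$ unless $\pi$ is empty.

Take two such laws $\pi^-$ and $\pi^+$, with densities $\rho^\pm,\sigma^\pm,y^\pm$.
Let $T\to\infty$ be the scale parameter. The system occupies the sites
$-X<x\le X$, where $T^2\le X\le T^{m_0}$ for some fixed $m_0$. Initially the boxes
are independent, with law $\pi^-$ for $x\le0$ and $\pi^+$ for $x>0$.

Let $p(t)_{\le x}$ be the part of $p(t)$ up to site $x$. Define the heights
\begin{equation}\label{eq:heights}
\begin{split}
N(x,t)&=N(p(t)_{\le x})-N(p(0)_{\le0}),\\
h(x,t)&=P(p(t)_{\le x})-P(p(0)_{\le0})-t\kappa .
\end{split}
\end{equation}
They satisfy the identity
\begin{equation}\label{eq:exact}
h(x,t)+AN(x,t)=x\Lambda-t\kappa .
\end{equation}
Let $\G$ be the Banach space of real vectors $g$ with
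$\|g\|=\sup_\alpha|g_\alpha|/k<\infty$. For $c\in\G$ we study the {\em charge}
\[
Q_c(x,t)=\langle c,N(x,t)\rangle .
\]
For $c_{(b,j)}=j\delta_{ab}$, the difference $Q_c(x,t)-Q_c(x',t)$ is the number of
letters greater than $a$ in the interval $(x',x]$, minus that number for empty
boxes. So the charges include the ball counts of every color, as well as the
energies and the numbers of strings of each type. The variable $-Q_c(0,t)$ is the
integrated current through the origin.

\subsection{Hydrodynamic equation}

\begin{lemma}\label{le:solve}
Let $f_\alpha:\R\to\R$ be nondecreasing, with $f_\alpha(0)=0$ and Lipschitz
constant at most $\gamma^{-1}e^{-\gamma k}$.
\begin{itemize}
\item[(1)] For $g\in\G$, the equation $s+Af(s)=g$ has a unique solution $s\in\G$.
It is Lipschitz in $g$, with a constant depending only on $n$ and $\gamma$.
\item[(2)] Let $f(s)=ys$ and $g=\Lambda$. If all $y_\alpha>0$, or if $B$ has a
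factor of every height, then all $s_\alpha>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $s,s'$ be solutions for $g,g'$. Write $\delta s=s-s'$, $\delta g=g-g'$ and
$d=f(s)-f(s')=\tilde y\,\delta s$, where
$0\le\tilde y_\alpha\le\gamma^{-1}e^{-\gamma k}$. Since $Ad=\delta g-\delta s$,
\[
\langle d,Ad\rangle=\sum_\alpha\tilde y_\alpha\,\delta s_\alpha
(\delta g_\alpha-\delta s_\alpha)\le\frac14\sum_\alpha\tilde y_\alpha\,
\delta g_\alpha^2=O(\|\delta g\|^2).
\]
The matrix $A$ is positive semidefinite, so
$|(Ad)_\alpha|^2\le2k\langle d,Ad\rangle$. Hence $\|\delta s\|=O(\|\delta g\|)$.

The same bound holds with $\lambda f$ in place of $f$, uniformly in
$0\le\lambda\le1$. Moreover $s\mapsto Af(s)$ is Lipschitz on $\G$. By the
contraction principle, solvability for all $g$ passes from $\lambda$ to
$\lambda+\epsilon$, with $\epsilon>0$ independent of $\lambda$. It is trivial at
$\lambda=0$, so it holds at $\lambda=1$.

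(2) The vector $s=\Lambda-A(ys)$ is bounded. Taking second differences in $k$ gives
\begin{equation}\label{eq:Y}
2(1+y_\alpha)s_\alpha=L_\alpha+s_{(a,k-1)}+s_{(a,k+1)}
+(ys)_{(a-1,k)}+(ys)_{(a+1,k)},
\end{equation}
where terms with indices out of range are zero. Let
$F_k=\sum_a\max(-s_{(a,k)},0)$. Take negative parts in (\ref{eq:Y}) and sum over
$a$. This gives $2F_k\le F_{k-1}+F_{k+1}$. Since $F$ is nonnegative and bounded
and $F_0=0$, we get $F=0$, that is, $s\ge0$.

If $s_\alpha=0$, every term in (\ref{eq:Y}) vanishes. Then $s$ and $L$ vanish on
the whole color $a$. If $y>0$, this spreads to all colors. Either hypothesis gives
a contradiction.
\end{proof}

When $f(s)=ys$ we write $g^{\dr}$ for the solution, and we define $A^{\dr}$ column
by column. In the situation of (2) we set
\begin{equation}\label{eq:sv}
\sigma=\Lambda^{\dr},\qquad v_\alpha=\kappa^{\dr}_\alpha/\sigma_\alpha,
\end{equation}
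and define $D_\alpha$ by (\ref{eq:D}). For $y=y^\pm$ we recover
$\sigma=\sigma^\pm$, by Lemma \ref{le:mean}.

From now on
\[
f_\alpha(s)=y^+_\alpha s\quad(s\ge0),\qquad f_\alpha(s)=y^-_\alpha s\quad(s\le0).
\]
For $\zeta\in\R$ and $\tau\ge0$, let $s(\zeta,\tau)\in\G$ be the solution of
\begin{equation}\label{eq:euler}
s+Af(s)=\zeta\Lambda-\tau\kappa .
\end{equation}
Subtracting two such equations and applying Lemma \ref{le:solve}(2) shows that
$s_\alpha(\zeta,1)$ is strictly increasing in $\zeta$. By homogeneity and
continuity, $s(\zeta,1)/|\zeta|\to s(\pm1,0)=\pm\sigma^\pm$ as $\zeta\to\pm\infty$.
Therefore $s_\alpha(\cdot,1)$ has a unique zero $\zeta_\alpha$. We call it the
{\em speed of the front} $\alpha$.

\subsection{Main theorem}
Let $W_\alpha$ be independent two-sided Brownian motions with $W_\alpha(0)=0$ and
\[
\E\,W_\alpha(s)^2=y^\pm_\alpha(1+y^\pm_\alpha)|s|\qquad(\pm s\ge0).
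\]
Given $s=s(\zeta,\tau)$, put $W(s)=(W_\alpha(s_\alpha))_\alpha$. Let $\dot f$ be the
directional derivative of $f$ at $s$. Thus $\dot f_\alpha(V)=y^\pm_\alpha V$ if
$\pm s_\alpha>0$, and $\dot f_\alpha=f_\alpha$ if $s_\alpha=0$. For $\eta\in\R$, let
$V\in\G$ be the solution of
\begin{equation}\label{eq:V}
V+A\dot f(V)=\eta\Lambda-AW(s).
\end{equation}
The right hand side lies in $\G$ almost surely, because
$\sum_\alpha\E|W_\alpha(s_\alpha)|<\infty$.

\begin{theorem}\label{th:main}
Let $c\in\G$, $x=\lfloor\zeta T+\eta\sqrt T\rfloor$ and $t=\lfloor\tau T\rfloor$. As
$T\to\infty$,
\[
\frac{Q_c(x,t)-T\langle c,f(s)\rangle}{\sqrt T}\longrightarrow
\langle c,\dot f(V)+W(s)\rangle .
\]
The convergence holds in law and for all moments, jointly for finitely many
$(c,\zeta,\tau,\eta)$, with the same Brownian motions $W_\alpha$.
\end{theorem}

\begin{corollary}\label{cor:gauss}
Suppose that $\zeta\ne\zeta_\beta$ for all $\beta$, and put $y_\beta=y^\pm_\beta$
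when $\pm(\zeta-\zeta_\beta)>0$. Then
$(Q_c(\lfloor\zeta t\rfloor,t)-t\langle c,f(s(\zeta,1))\rangle)/\sqrt t$, with
$t=T$, converges to a centered Gaussian variable, and
\[
\lim_{t\to\infty}\frac{\operatorname{Var}Q_c(\lfloor\zeta t\rfloor,t)}{t}
=\sum_\beta(c^{\dr}_\beta)^2\,\sigma_\beta\,y_\beta(1+y_\beta)\,|\zeta-v_\beta| .
\]
If $\pi^-=\pi^+$, this holds for every $\zeta$.
\end{corollary}

\begin{proof}
Here $f(s)=ys$ and $\dot f(V)=yV$, so $s_\beta=\sigma_\beta(\zeta-v_\beta)$. Put
$M=yV+W(s)$. At $\eta=0$ we have $V=-AM$. Therefore
\[
\langle c,M\rangle=\langle c^{\dr}+A(yc^{\dr}),M\rangle
=\langle c^{\dr},M-yV\rangle=\langle c^{\dr},W(s)\rangle .\qedhere
\]
\end{proof}

Call the front $\alpha$ {\em simple} if $\zeta_\beta\ne\zeta_\alpha$ for all
$\beta\ne\alpha$. The states on its two sides are described by vectors $y^<$ and
$y^>$. For $\beta\neq\alpha$, both have the entry $y^\pm_\beta$ when
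$\pm(\zeta_\alpha-\zeta_\beta)>0$. The remaining entries are
$y^<_\alpha=y^-_\alpha$ and $y^>_\alpha=y^+_\alpha$. Let $\sigma^\gtrless$ be the
corresponding vectors (\ref{eq:sv}), and put
$\varrho^\gtrless=\langle c,y^\gtrless\sigma^\gtrless\rangle$.

\begin{corollary}\label{cor:front}
Let $\alpha$ be a simple front. Then $D_\alpha$ takes the same value for $y^<$ and
$y^>$. Put $t=T$ and $x_\eta=\lfloor\zeta_\alpha t+\eta\sqrt t\rfloor$. There is a
centered Gaussian variable $\Delta$ of variance $D_\alpha$ such that, jointly in
$c$ and $\eta'<\eta$,
\[
\frac{Q_c(x_\eta,t)-Q_c(x_{\eta'},t)}{\sqrt t}\longrightarrow
\int_{\eta'}^{\eta}\bigl(\varrho^<\,1_{\omega<\Delta}
+\varrho^>\,1_{\omega>\Delta}\bigr)d\omega .
\]
The expectation of the left hand side converges to
\[
\int_{\eta'}^{\eta}\Bigl(\varrho^>+\frac{\varrho^<-\varrho^>}{2}
\erfc\frac{\omega}{\sqrt{2D_\alpha}}\Bigr)d\omega ,
\]
where the integrand is a step function if $D_\alpha=0$.
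\end{corollary}

\begin{proof}
Let $s=s(\zeta_\alpha,1)$ and first dress with $y=y^>$. Since $s_\alpha=0$, we have
$f(s)=ys$. Hence $s_\beta=\sigma_\beta(\zeta_\alpha-v_\beta)$, and in particular
$v_\alpha=\zeta_\alpha$. The linear equation $V+A(yV)=\eta\Lambda-AW(s)$ has the
solution $V^>(\eta)=\eta\sigma^>-A^{\dr}W(s)$. Its $\alpha$ component vanishes at
$\eta=\Delta$, where
\[
\Delta=\sigma_\alpha^{-1}\sum_\beta A^{\dr}_{\alpha\beta}W_\beta(s_\beta).
\]
This is a centered Gaussian variable with variance (\ref{eq:D}).

The vectors $y^<$ and $y^>$ differ only at $\alpha$. So $V^\circ=V^>(\Delta)$ also
solves the linear equation for $y^<$ at $\eta=\Delta$. Consequently $y^<$ gives the
same $\Delta$ and the same $D_\alpha$. Since $\sigma^\gtrless_\alpha>0$, the solution
of (\ref{eq:V}) is
\[
V(\eta)=V^\circ+(\eta-\Delta)\sigma^\gtrless\qquad\text{for }\eta\gtrless\Delta .
\]
Thus $\langle c,\dot f(V(\eta))\rangle$ is continuous in $\eta$, with slope
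$\varrho^\gtrless$ for $\eta\gtrless\Delta$. Now apply Theorem \ref{th:main}.
\end{proof}

In a homogeneous state the same constant governs the spreading of the normal modes
\begin{equation}\label{eq:xi}
\xi_\alpha(x,t)=N_\alpha(x,t)-f_\alpha(h_\alpha(x,t)).
\end{equation}
For $\pi^-=\pi^+$ the function $f_\alpha$ is linear. By (\ref{eq:NE}), $\xi_\alpha$ is
then a finite linear combination of energies, $x$ and $t$.

\begin{theorem}\label{th:mode}
Let $\pi^-=\pi^+$ and fix $\alpha$. As $T\to\infty$,
\[
T^{-1/4}\,\xi_\alpha\bigl(\lfloor v_\alpha\tau T+\eta\sqrt T\rfloor,
\lfloor\tau T\rfloor\bigr)\longrightarrow
\sqrt{\sigma_\alpha y_\alpha(1+y_\alpha)}\;\mathcal B\bigl(\eta-\Delta(\tau)\bigr)
\]
in law and for all moments, jointly for finitely many $(\eta,\tau)$. Here
$\mathcal B$ is a standard two-sided Brownian motion, and $\Delta$ is an independent
Brownian motion with $\E\Delta(\tau)^2=D_\alpha\tau$.
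\end{theorem}

In particular, the limiting two-point function of the density
$\partial_\eta\xi_\alpha$ between times $0$ and $\tau$ is
$\sigma_\alpha y_\alpha(1+y_\alpha)$ times a Gaussian kernel of variance
$D_\alpha\tau$.

\begin{remark}
We prove (\ref{eq:erf}) after summation over windows of length proportional to
$\sqrt t$, and make no claim at single sites. If several fronts have the same
speed, Theorem \ref{th:main} still gives the profile through (\ref{eq:V}), but we
do not claim that it is a single error function in general.
\end{remark}

\begin{example}\label{ex:one}
For the one-color system, $n=1$ and $B=B^{1,1}$, the conclusion of Corollary
\ref{cor:front} holds at {\em every} front. Put $\tau=1$ and $s_0=\zeta$. Then
(\ref{eq:euler}) gives
\[
s_{k-1}+s_{k+1}=2s_k+2f_k(s_k)+\delta_{kl}\qquad(k\ge1),
\]
so $|s_k|$ is convex away from $k=l$. Also $s$ is bounded if $l<\infty$.

Suppose that $s_i=s_j=0$ with $1\le i<j\le l$. Convexity and the recursion give
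$s_k=0$ for $0\le k\le l$. For $l=\infty$ this contradicts (\ref{eq:euler}). For
$l<\infty$ it gives $s_{l+1}=1$, and then convexity makes $s$ unbounded. Next, if
$s_j=0$ for some $j\ge l$, then boundedness, convexity and the recursion give
$s_k=0$ for all $k\ge l$. Therefore the fronts $k<l$ are simple, and those with
$k\ge l$ have a common speed.

At this last front $W_k(s_k)=0$ for $k\ge l$. The same convexity argument shows
that $V^>_l=0$ forces $V^>_k=0$ for all $k\ge l$. So the proof of Corollary
\ref{cor:front} applies with $\alpha=(1,l)$, when all the entries $k\ge l$ of $y$
are switched together.

For instance, let $l=2$, let the right half be empty, and let $z=z_2/z_1$ on the
left. From (\ref{eq:dens}),
\[
\sigma^-_j=\frac{(1-z)(1+z^{j+1})}{(1+z)(1-z^{j+1})},\qquad
y^-_j=\frac{z^j(1-z)^2}{(1-z^j)(1-z^{j+2})}.
\]
At $\zeta_1=\sigma^-_2/\sigma^-_1$ the solution is $s_1=0$ and
$s_j=-\sigma^-_j/\sigma^-_1$ for $j\ge2$. Summing the second differences of
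(\ref{eq:V}) against $\sigma^-_j$ gives
$\Delta=(2/\sigma^-_1)\sum_{j\ge2}\sigma^-_jW_j(s_j)$. Hence
\[
D_1=\frac4{(\sigma^-_1)^3}\sum_{j\ge2}(\sigma^-_j)^3\,y^-_j(1+y^-_j)=4z^2+O(z^3).
\]
This agrees with the dilute picture, in which a soliton of length $1$ is overtaken
at rate $z^2$ and is displaced by two sites each time.
\end{example}

\section{Counting strings in a part of a path}\label{sec:det}

\subsection{Approximate additivity}

\begin{lemma}\label{le:add}
Let $p,p'$ be arbitrary paths and let $\chi\in B^{a,k}$.
\begin{itemize}
\item[(1)] $|E(\chi;p)-E_\alpha(p)|\le nk$.
\item[(2)] $N_\alpha(p\ot p')\ge N_\alpha(p)-4nk$ and
$P_\alpha(p\ot p')\ge P_\alpha(p)-6nk$.
\item[(3)] If $p'$ is highest, then $E$, $N$ and $P$ are additive on $p\ot p'$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $\varepsilon_i(p)>k\delta_{ia}=\varphi_i(u^{a,k})$, then
$\tilde e_i(u^{a,k}\ot p)=u^{a,k}\ot\tilde e_ip$, so $\tilde e_i$ does not change
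$E_\alpha(p)$. In any case it lowers $E_\alpha(p)$ by $0$ or $1$, by (A4) and (A5).
Hence the maximal power of $\tilde e_i$ lowers $E_\alpha$ by at most $k\delta_{ia}$.
Let $p^+$ be the highest element in the classical component of $p$. By (A6),
\begin{equation}\label{eq:hw}
0\le E_\alpha(p)-E_\alpha(p^+)\le nk .
\end{equation}
The highest element in the component of $\chi\ot p$ has the form $u^{a,k}\ot p''$,
with $p''$ in the component of $p$. So $E(\chi;p)=E_\alpha(p'')$, and (1) follows
from (\ref{eq:hw}).

(2) We have $E_\alpha(p\ot p')=E_\alpha(p)+E(\chi';p')$ for some $\chi'$. By (1) and
(\ref{eq:NE}), both $N_\alpha$ and $P_\alpha$ are additive up to an error of at most
$4nk$. Now $N_\alpha(p')\ge0$, and $P_\alpha(p')\ge-2nk$ by (\ref{eq:hw}) and (A2).

(3) If $p'$ is highest, the operators $\tilde e_i$ act on the first factor of
$\chi'\ot p'$. They raise it to $u^{a,k}\ot p'$, so $E(\chi';p')=E_\alpha(p')$.
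\end{proof}

\subsection{Counting function of the riggings}

\begin{proposition}\label{pr:sand}
Let $\nu_\alpha(s)$ be the number of strings of type $\alpha$ in $\RC(p\ot p')$
with rigging at most $s$. Then
\[
\nu_\alpha\bigl(P_\alpha(p)-6nk-1\bigr)\le N_\alpha(p)\le
\nu_\alpha\bigl(P_\alpha(p)\bigr)+4nk+1 .
\]
\end{proposition}

\begin{proof}
Apply the reduction (A1) to $p\ot p'$ until only $p$ remains, and read the steps
backwards. This gives paths $p=q_0,q_1,\ldots,q_m=p\ot p'$, each having $p$ as a
prefix. A string that occurs in only one of $\RC(q_i)$ and $\RC(q_{i+1})$ is
singular there. At most one string of type $\alpha$ is lost in each step.

By Lemma \ref{le:add}(2), $P_\alpha(q_i)\ge P_\alpha(p)-6nk$ for all $i$. Strings of
type $\alpha$ with smaller rigging are never singular, so they are the same for all
$q_i$. This proves the first inequality.

Let $i$ be the last index with $P_\alpha(q_i)\le P_\alpha(p)$. All strings of type
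$\alpha$ in $\RC(q_i)$ have rigging at most $P_\alpha(p)$. At most one of them is
lost in the next step. The others are never singular again, so they survive. Thus
$\nu_\alpha(P_\alpha(p))\ge N_\alpha(q_i)-1\ge N_\alpha(p)-4nk-1$.
\end{proof}

\subsection{Time evolution}
The following is Proposition 2.6 of \cite{KOSTY}, where it is stated for highest
paths in products of rows.

\begin{proposition}\label{pr:flow}
For any path $p$, $\RC(u^{r,l}\ot p)$ is obtained from $\RC(p)$ by adding
$\kappa_\alpha$ to the rigging of each string of type $\alpha$.
\end{proposition}

\begin{proof}
$\RC(u^{r,l})$ is empty, and the factor $u^{r,l}$ adds $\kappa_\alpha$ to the vacancy
numbers. The shift therefore preserves the set of singular strings, and the claim
follows by induction along the steps (A1).
\end{proof}

\begin{corollary}\label{cor:mono}
For every initial state and any two points $(x,t)$ and $(x',t')$,
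\begin{equation}\label{eq:mono}
h_\alpha(x,t)<h_\alpha(x',t')-6nk\quad\Longrightarrow\quad
N_\alpha(x,t)\le N_\alpha(x',t')+4nk+1 .
\end{equation}
Moreover
\begin{equation}\label{eq:apriori}
|h_\alpha(x,t)|+|N_\alpha(x,t)|=O(|x|+kt).
\end{equation}
\end{corollary}

\begin{proof}
We have $(u^{r,l})^{\ot t}\ot p(0)\simeq p(t)\ot\chi_t\ot\cdots\ot\chi_1$. By (A3)
and Proposition \ref{pr:flow}, the rigged configuration of the right hand side is
$\RC(p(0))$ with the riggings shifted by $t\kappa$. Apply Proposition \ref{pr:sand}
to its prefix $p(t)_{\le x}$. With $\nu_\alpha$ the counting function of
$\RC(p(0))$, and with $\tilde P=P_\alpha(p(t)_{\le x})-t\kappa_\alpha$, we get
\[
\nu_\alpha(\tilde P-6nk-1)\le N_\alpha(p(t)_{\le x})\le\nu_\alpha(\tilde P)+4nk+1 .
\]
The function $\nu_\alpha$ is nondecreasing and does not depend on $(x,t)$. This
proves (\ref{eq:mono}).

In the same way, $p(0)_{\le x}$ has the same energies as $p(t)_{\le x}$ followed by
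$t$ carriers. Each carrier contributes at most $nk$ to $E_\alpha$, and each box
contributes $O(1)$. Now (\ref{eq:apriori}) follows from (\ref{eq:NE}) and
(\ref{eq:exact}).
\end{proof}

\section{Random paths}\label{sec:random}

In this section the boxes are independent with one law $\pi$. For a word $w$ in the
boxes, $|w|$ is its length and $\pi(w)$ is its probability.

\subsection{Decomposition into blocks}
A {\em block} is a nonempty highest word having no nonempty proper suffix that is
highest. Every highest word is a concatenation of blocks. If $\pi$ is empty, we use
the single block consisting of one empty box. It has $N=0$ and $P=\Lambda\ge1$, and
the assertions below are immediate. So the proofs assume that $\pi$ is not empty.

We need two special highest words. Let $d$ and $m$ be positive multiples of $n+1$,
with $m$ large compared with $d$. The inverse Cartan matrix has positive entries in
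$\frac1{n+1}\Z$. Hence there are positive integers $N_{(b,1)}$ with
$\sum_bC_{ab}N_{(b,1)}=m\Lambda_{(a,1)}-d$ for all $a$. With no longer strings, all
the vacancy numbers are at least $d$. By (A2), there is a highest word $w_*$ with
\begin{equation}\label{eq:wstar}
P_\alpha(w_*)\ge1\ \text{ for all }\alpha,\qquad\wt_i(w_*)\ge1\ \text{ for all }i .
\end{equation}
If $d\ge2k$, we may add a string of type $\alpha$ and keep the vacancy numbers
nonnegative. So some highest word has $N_\alpha>0$.

\begin{lemma}\label{le:block}
The numbers $\pi(w)$ define a probability on blocks, under which $|w|$ has an
exponential tail.
\begin{itemize}
\item[(1)] The boxes on $x\le0$ form a concatenation $\cdots w_{-2}w_{-1}$ of
independent blocks with this law.
\item[(2)] The boxes on $x>0$ form a concatenation $w_0w_1w_2\cdots$. Here
$w_1,w_2,\ldots$ are independent blocks with this law, and $w_0$ is a word whose
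length has an exponential tail.
\end{itemize}
\end{lemma}

\begin{proof}
Decomposing $B$ into $i$-strings and using $z_i>z_{i+1}$, we see that $\wt_i$ has
positive mean under $\pi$.

(1) Read the boxes leftwards from $0$. By (\ref{eq:eps}), the vector
$(\varepsilon_i)_{i=1}^n$ of the word read so far is a Markov chain on
$\Z_{\ge0}^n$. For small $\lambda>0$, the function $F=\sum_ie^{\lambda\varepsilon_i}$
satisfies the drift condition $\E[F_{\rm next}\mid F]\le(1-\gamma)F+O(1)$. From any
bounded set, reading a fixed power of $w_*$ brings the chain to $0$. So the first
return time to $0$ has an exponential tail \cite[Chapter 15]{MT}. The word read by
that time is a block $w$, and it occurs with probability $\pi(w)$. Now iterate.

(2) Call $x\ge0$ a {\em cut} if the word on $(x,x']$ is highest for all $x'>x$. By
the positive drift, the $\varepsilon_i$ of the words on $(0,x']$ are almost surely
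bounded in $x'$. Putting a power of $w_*$ in front shows that a given site is a cut
with probability $\theta>0$. By ergodicity there are infinitely many cuts.

The word $w_0$ before the first cut has no nonempty highest suffix, and the words
between consecutive cuts are blocks. Conversely, given such words $w_0,\ldots,w_j$,
their right ends are the first $j+1$ cuts exactly when the last of them is a cut.
So they occur with probability $\theta\,\pi(w_0)\pi(w_1)\cdots\pi(w_j)$. This proves
the independence. It also shows that $|w_0|=x$ has probability
$\theta\,\mathbb P(|w_{-1}|>x)$.
\end{proof}

Let $w$ be a random block, and put $\ell=\E|w|$ and
$\xi_\alpha(w)=N_\alpha(w)-y_\alpha P_\alpha(w)$.

\begin{lemma}\label{le:mean}
We have $\E N(w)=\ell\rho$ and $\E P(w)=\ell\sigma$, and hence
$\sigma+A\rho=\Lambda$. Moreover $\sigma_\alpha\ge\gamma$ and
$y_\alpha=O(e^{-\gamma k})$, and $y_\alpha>0$ unless $\pi$ is empty. The variable
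$\xi_\alpha(w)$ is centered, and each of its $L^m$ norms decays exponentially in $k$.
\end{lemma}

\begin{proof}
The combinatorial $R$ is a bijection that preserves weights. So if the carrier $\chi$
has law $\pi$, it still has law $\pi$ after passing each box. Thus $E(\chi;p)$ has
mean $me_\alpha$ for a word $p$ of $m$ boxes. By Lemma \ref{le:add}(1),
$\E E_\alpha(p)/m\to e_\alpha$. By Lemma \ref{le:add}(3) and the law of large
numbers, this limit is also $\E E_\alpha(w)/\ell$. The formulas for the means follow.

All $P_\alpha(w)$ are nonnegative. By (\ref{eq:wstar}), for each $\alpha$ one of the
finitely many blocks composing $w_*$ has $P_\alpha\ge1$. So $\sigma_\alpha\ge\gamma$.
Similarly $\rho_\alpha>0$. Finally, $N_\alpha(w)$ and $P_\alpha(w)$ are $O(|w|)$, and
$N_\alpha(w)=0$ unless $|w|\ge\gamma k$. The remaining claims follow from the
exponential tail of $|w|$.
\end{proof}

\subsection{Covariance}
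For $n=1$, the next statement is closely related to the independence of the soliton
components proved in \cite{FG}.

\begin{proposition}\label{pr:cov}
$\E\,\xi_\alpha(w)\xi_\beta(w)=\delta_{\alpha\beta}\,\ell\,\sigma_\alpha\,
y_\alpha(1+y_\alpha)$.
\end{proposition}

\begin{proof}
Condition on $0$ being a cut, so that the boxes on $x>0$ form independent blocks
$w_1w_2\cdots$. Let $q$ be the word of the first $m$ boxes, and let $\nu_\alpha$ be
the counting function of $\RC(q)$. We compute in two ways the limit law of
\[
Y_\alpha=m^{-1/2}\Bigl(\nu_\alpha\bigl(\lfloor P_\alpha(q)/2\rfloor\bigr)
-\tfrac12N_\alpha(q)\Bigr)
\]
for finitely many $\alpha$. Note that $N(q)/m\to\rho$ and $P(q)/m\to\sigma$.

By (\ref{eq:eps}), the conditional probability of a highest word $q$ depends only on
its weight, and the weight is determined by $N(q)$. So, given $N(q)$, the rigged
configuration is uniformly distributed. By (A2), the riggings of different types are
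then independent. Those of type $\alpha$ form a uniform multiset of size
$N=N_\alpha(q)$ in $\{0,\ldots,P\}$, where $P=P_\alpha(q)$. Hence
$\nu_\alpha(\lfloor P/2\rfloor)$ is binomial with $N$ trials and a success probability
of law $\mathrm{Beta}(\lfloor P/2\rfloor+1,P-\lfloor P/2\rfloor)$. It is asymptotically
normal, with mean $N/2+O(1)$ and variance $(N+N^2/P)/4$. Thus the $Y_\alpha$ converge
to independent centered Gaussian variables of variances
$\sigma_\alpha y_\alpha(1+y_\alpha)/4$.

For the second computation, put $S_\alpha(J)=\sum_{j=1}^J\xi_\alpha(w_j)$. Let $J_1$
be the last index with $P_\alpha(w_1\cdots w_{J_1})\le\lfloor P/2\rfloor$. Let $J_2$
be the first index with $P_\alpha(w_1\cdots w_{J_2})>\lfloor P/2\rfloor+6nk$.
Proposition \ref{pr:sand} gives
\[
N_\alpha(w_1\cdots w_{J_1})-4nk-1\le\nu_\alpha(\lfloor P/2\rfloor)\le
N_\alpha(w_1\cdots w_{J_2}).
\]
For $i=1,2$ we have $J_i/m\to1/(2\ell)$, and
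$N_\alpha(w_1\cdots w_{J_i})=y_\alpha P/2+S_\alpha(J_i)+o(\sqrt m)$ in probability.
Likewise $N=y_\alpha P+S_\alpha(\lfloor m/\ell\rfloor)+o(\sqrt m)$. By Donsker's
theorem,
\[
Y_\alpha=m^{-1/2}\Bigl(S_\alpha(\lfloor m/2\ell\rfloor)
-\tfrac12S_\alpha(\lfloor m/\ell\rfloor)\Bigr)+o(1).
\]
The limit is Gaussian with covariance $\E\,\xi_\alpha(w)\xi_\beta(w)/(4\ell)$.
Comparing the two answers proves the claim.
\end{proof}

\section{Proof of the limit theorems}\label{sec:proof}

Extend the initial state independently to all of $\Z$, and decompose its two halves
by Lemma \ref{le:block}. Let $\ell^\pm$ be the mean block lengths. For $J>0$, put
\begin{align*}
U_\alpha(J)&=\sum_{j=1}^JP_\alpha(w_j), &
U_\alpha(-J)&=-\sum_{j=1}^JP_\alpha(w_{-j}),\\
S_\alpha(J)&=\sum_{j=1}^J\xi_\alpha(w_j), &
S_\alpha(-J)&=-\sum_{j=1}^J\xi_\alpha(w_{-j}),
\end{align*}
where $\xi_\alpha(w_{\pm j})$ is formed with $y^\pm$. Let $x_J$ be the right end of
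$w_J$, and let $x_{-J}$ be the left end of $w_{-J}$. At $J=0$ all these quantities
are zero. We consider points with $|x|+t=O(T)$.

\subsection{Comparison with the initial state}
Put $K=(\log T)^2$. Let $\Omega$ be the event that $|w_j|\le K$ for all $|j|\le X$, and
that
\begin{equation}\label{eq:growth}
|U_\alpha(J)|\ge\gamma|J|\qquad\text{for all }\alpha\text{ and all }|J|\ge\sqrt T .
\end{equation}
The probability of the complement of $\Omega$ decays faster than any power of $T$. For
the first condition this follows from Lemma \ref{le:block} and $X\le T^{m_0}$. For the
second, apply the Chernoff bound to the numbers of occurrences of the blocks composing
$w_*$. The quantities in Theorems \ref{th:main} and \ref{th:mode} are bounded by a power
of $T$. So the complement of $\Omega$ affects neither their limit laws nor their limit
moments, and we work on $\Omega$.

The path $p(0)$ is a concatenation of words of length at most $K$. All of them are
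highest, except possibly $w_0$ and the leftmost one. By Lemma \ref{le:add}(3) and (A1),
all its strings have length at most some $K_1=O(K)$. The same holds for every
$p(t)_{\le x}$, since it is a prefix of a path with the same string lengths as $p(0)$.
Therefore
\begin{equation}\label{eq:long}
N_\alpha(x,t)=0\qquad(k>K_1).
\end{equation}
We take $K_1\ge K$. Recall the definition (\ref{eq:xi}) of $\xi_\alpha(x,t)$.

\begin{lemma}\label{le:match}
On $\Omega$, for each $(x,t)$ and each $\alpha$ with $k\le K_1$, there is an integer
$J_\alpha=O(kT)$ such that
\[
h_\alpha(x,t)=U_\alpha(J_\alpha)+O(K),\qquad
\xi_\alpha(x,t)=S_\alpha(J_\alpha)+O(K).
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{le:add}(3) and the fact that $JU_\alpha(J)\ge0$. For $x_J$ inside the
system, they give
\begin{equation}\label{eq:init}
\begin{split}
h_\alpha(x_J,0)&=U_\alpha(J)+O(K),\\
N_\alpha(x_J,0)&=f_\alpha(U_\alpha(J))+S_\alpha(J)+O(K).
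\end{split}
\end{equation}
The errors come from $w_0$ alone.

The sequence $(h_\alpha+N_\alpha)(x_J,0)$ has increments $O(K)$. By (\ref{eq:growth}),
(\ref{eq:apriori}) and $N_\alpha(w_j)\ge0$, it crosses the value
$(h_\alpha+N_\alpha)(x,t)$ at some $J=J_\alpha=O(kT)$. These indices correspond to sites
inside the system, because $K^2T=o(X)$.

Let $\delta h$ and $\delta N$ be the differences between the values at $(x,t)$ and at
$(x_{J_\alpha},0)$. Then $\delta h+\delta N=O(K)$. By (\ref{eq:mono}), $\delta h<-6nk$
implies $\delta N\le4nk+1$, and $\delta h>6nk$ implies $\delta N\ge-4nk-1$. Hence both
differences are $O(K)$. The lemma follows from (\ref{eq:init}), since $f_\alpha$ is
Lipschitz.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Write $h,N,\xi$ for the values at $(x,t)$. Put
\[
\hat\xi=\xi/\sqrt T,\qquad \hat h=(h-Ts)/\sqrt T .
\]

{\em Step 1: size of the noise.} By Lemma \ref{le:mean} and the inequalities of Doob and
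Marcinkiewicz-Zygmund, for each $m$ the $L^m$ norm of
$\max_{J=O(kT)}|S_\alpha(J)|$ is $O(\sqrt T\,e^{-\gamma_mk})$ with $\gamma_m>0$. The
errors in Lemma \ref{le:match} contribute $O(K^3)$ to $\sum_\alpha k|\xi_\alpha|$. For
$k>K_1$, we have $\xi_\alpha=O(kTe^{-\gamma k})$ by (\ref{eq:long}) and
(\ref{eq:apriori}). Consequently, for each $k_0\ge1$,
\begin{equation}\label{eq:tail}
\Bigl\|\,1_\Omega\sum_{\alpha:\,k\ge k_0}k\,|\hat\xi_\alpha|\,\Bigr\|_{L^m}
=O(e^{-\gamma_mk_0/2})+o(1).
\end{equation}

{\em Step 2: size of the response.} Define
\[
f^T_\alpha(V)=\frac{f_\alpha(Ts_\alpha+\sqrt T\,V)-Tf_\alpha(s_\alpha)}{\sqrt T}.
\]
These functions satisfy the hypotheses of Lemma \ref{le:solve}, uniformly in $T$. Since
$N=f(h)+\xi$, we have
\begin{equation}\label{eq:Nhat}
(N-Tf(s))/\sqrt T=f^T(\hat h)+\hat\xi .
\end{equation}
Subtracting $T$ times (\ref{eq:euler}) from (\ref{eq:exact}) gives
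\begin{equation}\label{eq:hhat}
\hat h+Af^T(\hat h)=\eta\Lambda-A\hat\xi+O(T^{-1/2})\quad\text{in }\G ,
\end{equation}
where the last term comes from the integer parts. Note that
$\|A\hat\xi\|\le2\sum_\alpha|\hat\xi_\alpha|$. By Lemma \ref{le:solve}(1) and
(\ref{eq:tail}), all the moments of $1_\Omega\|\hat h\|$ are bounded.

{\em Step 3: limit of the noise.} Fix $\alpha$. Step 2 shows that
$h_\alpha/T\to s_\alpha$ in probability. By Lemma \ref{le:match} and the law of large
numbers for $U_\alpha$,
\[
J_\alpha/T\longrightarrow s_\alpha/(\ell^\pm\sigma^\pm_\alpha)\qquad(\pm s_\alpha\ge0)
\]
in probability. By Donsker's theorem and Proposition \ref{pr:cov}, the processes
\begin{equation}\label{eq:donsker}
\omega\longmapsto T^{-1/2}S_\alpha\bigl(\lfloor T\omega/(\ell^\pm\sigma^\pm_\alpha)
\rfloor\bigr)\qquad(\pm\omega\ge0)
\end{equation}
converge jointly to the independent Brownian motions $W_\alpha$. Hence
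$\hat\xi_\alpha\to W_\alpha(s_\alpha)$. Together with (\ref{eq:tail}), this gives
$\hat\xi\to W(s)$ in law for the norm $\sum_\alpha k|\cdot_\alpha|$. The convergence is
joint for finitely many space-time points.

{\em Step 4: limit of the response.} We have
$f^T_\alpha(\hat h_\alpha)=\dot f_\alpha(\hat h_\alpha)$ if $s_\alpha=0$, and also if
$|\hat h_\alpha|\le\sqrt T|s_\alpha|$. In every case both sides are
$O(ke^{-\gamma k}\|\hat h\|)$. Therefore
\[
\sum_\alpha k\,|f^T_\alpha(\hat h_\alpha)-\dot f_\alpha(\hat h_\alpha)|\longrightarrow0
\]
in probability. We may thus replace $f^T$ by $\dot f$ in (\ref{eq:Nhat}) and
(\ref{eq:hhat}), with errors tending to zero. Lemma \ref{le:solve}(1), applied to
$\dot f$, shows that $\hat h\to V$ in $\G$, jointly with $\hat\xi\to W(s)$.

Pairing (\ref{eq:Nhat}) with $c$ gives the convergence in law. Steps 1 and 2 bound all
the moments, so the moments converge as well. \qed

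\subsection{Proof of Theorem \ref{th:mode}}
Take $\zeta=v_\alpha\tau$. Then $s_\beta=\tau\sigma_\beta(v_\alpha-v_\beta)$, and in
particular $s_\alpha=0$. Equation (\ref{eq:V}) is linear, and Step 4 gives
\[
\frac{h_\alpha}{\sqrt T}\longrightarrow\sigma_\alpha\bigl(\eta-\Delta(\tau)\bigr),\qquad
\Delta(\tau)=\frac1{\sigma_\alpha}\sum_\beta A^{\dr}_{\alpha\beta}\,
W_\beta\bigl(\tau\sigma_\beta(v_\alpha-v_\beta)\bigr).
\]
The process $\Delta$ is a Brownian motion with variance $D_\alpha\tau$.

By Lemma \ref{le:match} and (\ref{eq:growth}),
$|J_\alpha|=O(\sqrt T(1+|\hat h_\alpha|))$. The law of large numbers then gives
$J_\alpha/\sqrt T=\hat h_\alpha/(\ell\sigma_\alpha)+o(1)$ in probability. By Donsker's
theorem and Proposition \ref{pr:cov},
\[
T^{-1/4}S_\alpha\bigl(\lfloor\sqrt T\,\omega/\ell\rfloor\bigr)\longrightarrow
\sqrt{\sigma_\alpha y_\alpha(1+y_\alpha)}\;\mathcal B(\omega)
\]
as processes in $\omega$. On bounded sets of $\omega$, this process involves only blocks
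with $|j|\le T^{3/4}$. Those blocks contribute $o(1)$ to (\ref{eq:donsker}). Hence the
convergence is joint with that of (\ref{eq:donsker}), and $\mathcal B$ is independent of
the $W_\beta$. Since $\xi_\alpha=S_\alpha(J_\alpha)+O(K)$, the convergence in law follows.

For the moments, note that on $\Omega$
\[
|S_\alpha(J_\alpha)|\le\sum_{i\ge1}1_{|\hat h_\alpha|\ge i-1}\,
\max_{J=O(i\sqrt T)}|S_\alpha(J)| .
\]
The maximum has $L^{2m}$ norm $O(i^{1/2}T^{1/4})$. By Step 2, the probability of the
indicator decays faster than any power of $i$, uniformly in $T$. The Cauchy-Schwarz
inequality now bounds $T^{-1/4}1_\Omega S_\alpha(J_\alpha)$ in every $L^m$. \qed

\appendix
\section{Crystals and the KKR bijection}\label{app}

We use the following known facts. For the combinatorial $R$ and the local energy, see
\cite{Sh}. The bijection was constructed for highest paths in \cite{KSS} and for all paths
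in \cite{DS}. Those papers order the tensor factors oppositely. A summary in the present
conventions is in \cite[Sections 2 and 3]{LPS}.

\smallskip\noindent
{\bf (A1)} \cite{KSS,DS}
A rigging never exceeds the vacancy number of its string. The map $\RC$ is defined
recursively through the following reductions of the last factor of a path.
\begin{itemize}
\item A last factor $B^{1,1}$ is deleted. In each color at most one singular string is
shortened by one and made singular again. It disappears if its length becomes zero.
\item A last factor $B^{a,1}$ with $a\ge2$ is split into $B^{a-1,1}\ot B^{1,1}$. A singular
string of length one is added in each color less than $a$.
\item A last factor $B^{a,k}$ with $k\ge2$ is split into $B^{a,k-1}\ot B^{a,1}$. No string
is changed.
\end{itemize}
All other strings keep their lengths and riggings. Each step is reversed by a rule that
depends only on the letter involved, the lengths of the strings, and which strings are
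singular.

\smallskip\noindent
{\bf (A2)} \cite{KSS}
For a fixed tensor product, $\RC$ is a bijection from the highest paths onto the multisets
of strings for which all $P_\alpha\ge0$ and each rigging of type $\alpha$ lies in
$\{0,\ldots,P_\alpha\}$. For every path, $\wt_a(p)=P_{(a,k)}(p)$ when $k$ is large.

\smallskip\noindent
{\bf (A3)} \cite[Lemma 8.5]{KSS}
If $p\simeq p'$, then $\RC(p)=\RC(p')$. This extends from highest paths to all paths by (A5).

\smallskip\noindent
{\bf (A4)} \cite{Sa1}
For every path, $E_{(a,k)}(p)=\sum_j\min(k,j)N_{(a,j)}(p)$.

\smallskip\noindent
{\bf (A5)} \cite{Sch,DS,Sa2}
The map $\RC$ commutes with the classical Kashiwara operators. If $\tilde e_ap\ne0$, the
string lengths of $\tilde e_ap$ are obtained from those of $p$ by shortening one string of
color $a$ by one.

\smallskip\noindent
{\bf (A6)} \cite{Li}
Applying maximal powers of the $\tilde e_i$ along a reduced word of the longest permutation
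takes any path to the highest element of its classical component. In the reduced word
$(1)(2,1)\cdots(n,\ldots,1)$, each index occurs at most $n$ times.

\end{document}
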